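# Breaking the quadratic barrier for the sparse Fourier transform in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known dimension-independent sparse Fourier transforms on $\mathbb Z_{2^a}^d$ take almost quadratic time in the sparsity $k$ for exactly sparse signals, and time $\tilde O(k^{7/2})$ for arbitrary signals. We give a nonadaptive algorithm that runs in time $\tilde O(k^{1.626})$ on arbitrary signals. It has the $\ell_2/\ell_2$ and $\ell_\infty/\ell_2$ guarantees and needs no assumption on the noise or the dynamic range. With the usual additive error term, it extends to every finite abelian group. We also show that, on every finite abelian group, all coefficients carrying a $1/q$ fraction of the energy can be found in time almost linear in $q$.

## 1. Introduction

Let $G=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_d}$ have order $N$. We have query access to a signal $x=\sum_f\hat x(f)\chi_f$ on $G$. Norms of signals are averages and norms of coefficient vectors are sums, so $\|x\|_2=\|\hat x\|_2$. Let $\sigma_k$ be the $\ell_2$ distance from $\hat x$ to the nearest $k$-sparse vector. The sparse Fourier transform problem is to approximate $\hat x$ with error close to $\sigma_k$.

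As in [BKM+, CL], we count exact arithmetic operations and comparisons, with roots of unity available. The notation $\tilde O$ hides powers of $\log N$, with no further dependence on $d$. "Whp" means with probability $1-N^{-c}$ for any desired constant $c$. Logarithms are binary.

### Previous results

Time $\tilde O(k)$ is known in constant dimension [GMS, HIKP, Kap], but these algorithms pay a factor $(\log N)^{\Omega(d)}$. Nakos, Song and Wang [NSW] use nearly optimally few samples in every dimension, but take time $\tilde O(N)$. For $G=\mathbb Z_{2^a}^d$ and constant accuracy, the dimension-independent time bounds are as follows.

| Source | Signals | Time |
|---|---|---|
| Kapralov, Velingker, Zandieh [KVZ] | exactly sparse | $\tilde O(k^3)$ |
| Bringmann et al. [BKM+] | exactly sparse | $\tilde O(k^2\,2^{8\sqrt{\log k\log\log N}})$ |
| Bringmann et al. [BKM+] | every head coefficient at least $3\sigma_k$ | $\tilde O(k^3)$ |
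| Cheraghchi, Lyu (November 2026) [CL] | arbitrary | $\tilde O(k^{7/2})$ |
| **This paper** | arbitrary | $\tilde O(k^{1.626})$ |

Bringmann et al. left open whether strongly subquadratic time is possible, even without noise. They proved that the nonequispaced Fourier transform between $k$ arbitrary frequencies and $k$ arbitrary points has no strongly subquadratic algorithm under the Orthogonal Vectors Hypothesis. They presented this as a barrier for algorithms that peel off recovered frequencies. Cheraghchi and Lyu list groups with large prime factors as a further open question.

A related problem is to find all coefficients with $|\hat x(f)|^2\ge\|x\|_2^2/q$ [GL, KM]. For general abelian groups, Akavia, Goldwasser and Safra [AGS] solve it for bounded signals in time $\mathrm{poly}(q,\log N)$.

### New results

Let $\omega(1,2,1)$ be the exponent of multiplying an $n\times n^2$ matrix by an $n^2\times n$ matrix. Fix any constant $\gamma>\omega(1,2,1)/2$. Since $\omega(1,2,1)<3.2517$ [LU], we may take $\gamma=1.626$. Progress on rectangular multiplication (see [Uz] for recent bounds) transfers directly. Also fix any constant $\zeta>0$.

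**Theorem 1 (subquadratic sparse Fourier transform).** Let $0<\varepsilon\le1$. There is a nonadaptive randomized algorithm that, for every $x$, whp returns a $2k$-sparse $z$ and an $O(k/\varepsilon)$-sparse $z'$ with

$$\|\hat x-z\|_2^2\le(1+\varepsilon)\sigma_k^2+\delta\|x\|_2^2,\qquad \|\hat x-z'\|_\infty^2\le\frac{\varepsilon}{k}\left(\sigma_k^2+\delta\|x\|_2^2\right),$$

in each of the following settings.

- **(a)** The group is arbitrary and $0<\delta\le1/2$. The time is $\tilde O((k/\varepsilon)^\gamma\log\frac1\delta)$. The number of queries is $\tilde O((k/\varepsilon)\,2^{O(\sqrt{\log(k/\varepsilon)})}\log\frac1\delta)$, and is $\tilde O((k/\varepsilon)\log\frac1\delta)$ if the prime factors of $N$ are bounded.
- **(b)** The prime factors of $N$ are bounded and $\delta=0$. The time is $\tilde O((k/\varepsilon)^\gamma)$ and the number of queries is $\tilde O((k/\varepsilon)^{1+\zeta})$.

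No estimate of $\sigma_k$ or $\|x\|_2$ is needed. In particular, (b) recovers $k$-sparse signals exactly.

**Theorem 2 (heavy coefficients in almost linear time).** For every finite abelian group and $1\le q\le N$, a nonadaptive randomized algorithm whp returns a $4q$-sparse $z$ with $\|\hat x-z\|_\infty\le\|x\|_2/\sqrt q$. Its running time is

$$\tilde O\left(q\,2^{O(\sqrt{\log q\log\log N})}\right)\le\tilde O(q^{1+\zeta}).$$

Theorem 2 uses no fast matrix multiplication. Its exponent is optimal, since the output may need $\Omega(q)$ entries. Together with Lemma 10, it gives squared error $\sigma_k^2+\delta\|x\|_2^2$ in time $\tilde O((k/\delta)^{1+\zeta})$.

The improvement is in running time and generality. The sample bound $O(k\log k\log N)$ of [CL] is smaller than ours, and the exact algorithm of [BKM+] is deterministic. Almost linear time with $\delta=0$ remains open.

### Ideas and credit

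We use the second of two principles of the *simple set sketch* of Houen, Pagh and Walzer [HPW].

1. A decoder for a linear sketch need not certify what it peels. A false key becomes one more key of the residual, to be removed later. Section 6 resembles this. Iteration on a residual is also classical in sparse recovery [GMS, HIKP].
2. The location of a key is an implicit checksum: a key read from a bucket must hash to that bucket. In Section 5 this test makes misread buckets harmless and lets us handle large primes.

To make our decoder fast, we take all samples on **sumsets**. Peeling then becomes a rectangular matrix product, as in multipoint polynomial evaluation [NZ]. The lower bound of [BKM+] concerns arbitrary sample sets and does not apply. For Theorem 2 we use sumsets whose summands come from nested subgroups, so that different frequencies share almost all of their computation.

The search tree goes back to [GL, KM]. Detecting a node through its $L_1$ norm, using several sampling scales, is due to [CL]. Section 7 uses the idea of recursion with sparsity budgets from [BKM+], with all recursive calls sharing one sumset.

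## 2. Preliminaries

Write $e(\theta)=e^{2\pi i\theta}$ and $z^\vee=\sum_fz(f)\chi_f$. Put $\lambda=\lceil C\log(2N)\rceil$ for a sufficiently large constant $C$. Every group order and precision parameter below has logarithm $O(\log N+\log\lambda)$, which is at most a small fraction of $\lambda$. Medians of complex numbers are taken separately in the real and imaginary parts. Sumsets are lists, counted with multiplicity.

**Lemma 3 (sumset products).** Let $A,B$ be lists of at most $n$ group elements, and let $F$ be a set of at most $n^2$ frequencies. In time $\tilde O(n^{2\gamma})$ we can:

1. evaluate $z^\vee$ on $A+B$, for any $z$ supported on $F$;
2. compute $\sum_{a,b}Y(a,b)\overline{\chi_f(a+b)}$ for all $f\in F$, for any array $Y$.

*Proof.* Form the matrices $U_{af}=\chi_f(a)$ and $V_{bf}=\chi_f(b)$ in time $\tilde O(n^3)$. Note that $2\gamma>3$. The first task is the product $U\,\mathrm{diag}(z)V^{T}$. For the second, compute $Y\overline V$ and take $|F|$ inner products of length at most $n$. The exponent of matrix multiplication is invariant under permuting the three dimensions. ∎

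For $m$ a power of 4, a *random grid* of size $m$ is $A+B$, where $A$ and $B$ each consist of $\sqrt m$ independent uniform elements. Its points are uniform and pairwise independent: for any two index pairs, some summand occurs in only one of them.

**The tree.** In Sections 3, 4 and 7, all prime factors of $|G|$ are at most $P$. Fix a chain

$$\{0\}=G_0<G_1<\dots<G_\ell=G$$

with prime indices, enlarging one cyclic factor at a time. A *node* at depth $i$ is a character of $G_i$. Its children are its at most $P$ extensions to $G_{i+1}$. We write $f|_i$ for the restriction of $f$ to $G_i$.

For a function $y$ on $G_h$ and a node $c$ at depth $i\le h$, define

$$y_c(u)=\mathbb E_{v\in G_i}\,y(u+v)\overline{\chi_c(v)}=\sum_{f:\,f|_i=c}\hat y(f)\chi_f(u).$$

Then $\|y_c\|_2\le\|y\|_2$ and $y_c(u+v)=\chi_c(v)y_c(u)$ for $v\in G_i$. Moreover,

$$\|y_c\|_1\ge|\hat y(f)|\qquad\text{whenever }f|_i=c.\tag{1}$$

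## 3. From estimation to search

We construct two procedures. Each takes a function $y$ on some $G_h$ and a *precision* $q\ge1$, and is correct whp.

- **Estimate**$(y,F,q)$ returns $\hat y(f)$ to within $\|y\|_2/\sqrt q$, for all $f$ in a given list $F$.
- **Heavy**$(y,q)$ returns a $4q$-sparse $z$ with $\|\hat y-z\|_\infty\le\|y\|_2/\sqrt q$.

Neither procedure uses $\|y\|_2$, and both return zero values if $y=0$. We therefore analyze each call with the normalization $\|y\|_2=1$.

We repeatedly use the following **selection rule**. Suppose all candidates are estimated to within $1/(4\sqrt q)$. Then every candidate with $|\hat y(f)|\ge1/\sqrt q$ is among the $\lfloor4q\rfloor$ largest estimates. Indeed, any candidate ranked at least as high has true magnitude at least $1/(2\sqrt q)$, and by Parseval there are at most $4q$ such candidates.

### 3.1 Demand and probes

For a call with precision $q$, set $\eta=1/(\lambda^3\sqrt q)$. The *levels* are the numbers $s=\eta,2\eta,4\eta,\dots$ that are at most $1/\eta$. The *scales* are the powers of 4 in $[1,4/\eta^2]$. There are at most $\lambda$ of each. For a scale $m$, put

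$$Q_m=\frac{3200}{\eta^2m}=\frac{3200\lambda^6q}{m}.$$

Fix a node $c$ and let $p_s=\Pr_u[s<|y_c(u)|\le2s]$. Call the level $s$ *visible* if $p_ss\ge\eta$. The *demand* of $c$ is

$$D(c)=\max\{p_ss^2/\eta^2: s\text{ is visible}\},$$

with $D(c)=0$ if no level is visible. Demands are used only in the analysis.

A *probe* at depth $i$ and scale $m$ is the random function on $G_i$ given by

$$X(v)=\sum_{t=1}^m\xi_t\,y(u_t+v),$$

where $(u_t)$ is a random grid in $G_h$ and the $\xi_t$ are independent uniform signs.

The next lemma says that a node of small demand is easy to average, while a node of large demand is easy to find.

**Lemma 4.** Let $c$ be a node at depth $i$, and let $D=D(c)$.

- **(a)** We can write $y_c=a+b$ with $\|a\|_2\le2\eta\sqrt{\lambda D}$ and $\|b\|_1\le4\lambda\eta$.
- **(b)** If $D>0$, then $1\le D\le\eta^{-2}$. For the scale $m\in[D,4D)$, a probe at depth $i$ satisfies $|\hat X(c)|\ge\|X\|_2/\sqrt{Q_m}>0$ with probability at least $1/200$.

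*Proof.* (a) Let $a$ be the part of $y_c$ on visible levels. Each such level contributes at most $4p_ss^2\le4\eta^2D$ to $\|a\|_2^2$. Each invisible level contributes at most $2\eta$ to $\|b\|_1$. Values of magnitude at most $\eta$ contribute at most $\eta$. Values of magnitude above $1/\eta$ contribute at most $\eta\|y_c\|_2^2\le\eta$.

(b) Let $s$ attain the maximum and put $p=p_s$. We have $ps^2\le1$ and $Dp=(ps/\eta)^2\ge1$. This gives the bounds on $D$, and also $mp\ge1$.

Let $Z$ count the $t$ with $s<|y_c(u_t)|\le2s$. By pairwise independence, $\mathbb EZ=mp$ and $\mathbb EZ^2\le2(mp)^2$. By Paley–Zygmund, $Z\ge mp/2$ with probability at least $1/8$.

Now $\hat X(c)=\sum_t\xi_ty_c(u_t)$. The fourth absolute moment of a sum with random signs is at most three times the square of its second. So, given the grid, $|\hat X(c)|^2\ge Zs^2/2$ with probability at least $1/12$. Hence, with probability at least $1/96$,

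$$|\hat X(c)|^2\ge mps^2/4\ge m^2\eta^2/16.$$

Finally, $\mathbb E\|X\|_2^2=m$, so $\|X\|_2^2\le200m$ except with probability $1/200$. The claim follows from $1/96-1/200>1/200$. ∎

### 3.2 The search

**Heavy**$(y,q)$:

1. Let $L_0$ consist of the root.
2. For $i=1,\dots,h$, let $F$ be the set of children of $L_{i-1}$. For each scale $m$, do the following $\lambda$ times. Draw a probe $X$ at depth $i$ and scale $m$. Call Estimate$(X,F,16Q_m)$. Add the $\lfloor4Q_m\rfloor$ candidates with the largest estimates to $L_i$.
3. Call Estimate$(y,L_h,16q)$ and return the $\lfloor4q\rfloor$ largest estimates.

**Lemma 5.** If Estimate is correct whp, then so is Heavy.

*Proof.* Suppose $|\hat y(f)|\ge1/\sqrt q=\lambda^3\eta$. By (1) and Lemma 4(a), every ancestor of $f$ has positive demand.

Assume $f|_{i-1}\in L_{i-1}$. At the scale given by Lemma 4(b), the selection rule shows that each repetition adds $f|_i$ to $L_i$ with probability at least $1/400$. All repetitions fail with probability at most $e^{-\lambda/400}$.

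By a union bound, whp $L_h$ contains every such $f$. Step 3 retains all of them and estimates every retained coefficient accurately. Every omitted coefficient has magnitude below $1/\sqrt q$. ∎

On every execution, $|F|\le P\lambda^8q$, and $16Q_m\cdot m\le\lambda^7q$.

### 3.3 A first estimator

Draw a random grid of size in $[20q,80q)$. For all $f\in F$, average $y\overline{\chi_f}$ over the grid, using Lemma 3. By Chebyshev's inequality, each average is within $1/(2\sqrt q)$ of $\hat y(f)$ with probability at least $4/5$. Taking medians of $\lambda$ repetitions implements Estimate.

Reading a probe with grid $U+U'$ on the grid $A+B$ means reading $y$ on $(U+A)+(U'+B)$. This is again a sumset with two sides of equal size. We have proved the following.

**Proposition 6.** Heavy can be implemented in time $(Pq)^\gamma\lambda^{O(1)}$. Its queries are nonadaptive and lie on $\lambda^{O(1)}$ sumsets, each with sides of size at most $\lambda^{O(1)}\sqrt q$.

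## 4. Estimation in almost linear time

Fix an integer $K\ge\lambda^{28}$, the same in all recursive calls. Our second estimator calls Heavy at a much smaller precision to find the nodes of large demand. It then chooses a sumset for each frequency according to which of its ancestors were found.

**Estimate**$(y,F,q)$:

1. For each depth $i<h$ and each scale $m\ge K$, draw $\lambda$ probes $X$. Call Heavy$(X,16Q_m)$ on each. *Mark* the nodes in the returned supports at scale $m$. For $r\ge1$, let $\mathcal L_r$ be the set of nodes marked at some scale $m\ge K^r$.
2. Let $M$ be the least positive integer with $K^M\ge\eta^{-2}$. The *profile* of $f\in F$ is $(j_0,\dots,j_{M-1})$, where $j_0=h$ and
$$j_r=1+\max\{i:f|_i\in\mathcal L_r\}\qquad(r\ge1),$$
with $j_r=0$ if the set is empty. The sets $\mathcal L_r$ are nested, so $j_0\ge j_1\ge\cdots$.
3. For every possible profile, independently draw lists $W_r$ of $K$ independent uniform elements of $G_{j_r}$. Read $y$ on $W_0+\dots+W_{M-1}$. Let $Z_f$ be the average of $y\overline{\chi_f}$ over the sumset for the profile of $f$.
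4. Repeat step 3 a total of $\lambda$ times and return the medians.

Summing the support sizes over depths, repetitions and scales gives, on every execution,

$$|\mathcal L_r|\le\lambda^9q/K^r.\tag{2}$$

Along a chain of calls Estimate, Heavy, Estimate, the precision is multiplied by at most $\lambda^{14}/K\le K^{-1/2}$. All precisions are at least 1. So the recursion ends after $O(1+\log q/\log K)$ steps, in calls that have no probes to draw.

**Lemma 7.** This estimator is correct whp.

*Proof.* We use induction on the recursion, together with Lemma 5. Each call on a probe only needs to succeed with probability $1/2$, so failure probabilities do not accumulate. By Lemma 4(b) and the $\lambda$ repetitions, whp every node $c$ of depth below $h$ satisfies

$$D(c)>K^r\ \Longrightarrow\ c\in\mathcal L_r\qquad(r\ge1).\tag{3}$$

Condition on an outcome of step 1 satisfying (3). Fix $f$ and its profile. For $i<h$, let $\nu_i=|\{r:j_r>i\}|\ge1$. We claim that

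$$D(f|_i)\le K^{\nu_i}.\tag{4}$$

If $\nu_i=M$, this follows from $D(f|_i)\le\eta^{-2}$. Otherwise $j_{\nu_i}\le i$, so $f|_i\notin\mathcal L_{\nu_i}$, and (3) gives the claim.

Let $\mathcal A\varphi$ be the average of a function $\varphi$ over the random sumset. Every point of the sumset is uniform on $G_h$, so $\mathbb E|\mathcal A\varphi|\le\|\varphi\|_1$. Let $\Pi_i$ be the operator that averages over cosets of $G_i$. We next show that

$$\Pi_{i+1}\varphi=0\ \Longrightarrow\ \mathbb E|\mathcal A\varphi|^2\le K^{-\nu_i}\|\varphi\|_2^2.\tag{5}$$

Expand the square over pairs of index tuples in $[K]^M$. Suppose two tuples differ at a position $r$ with $j_r>i$. Then one of the two points has a summand that is absent from the other and is uniform on $G_{j_r}\supseteq G_{i+1}$. Averaging over that summand gives zero. The remaining pairs form a $K^{-\nu_i}$ fraction of all pairs, and each contributes at most $\|\varphi\|_2^2$. This proves (5).

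Put $Y_i=\Pi_i(y\overline{\chi_f})=\overline{\chi_f}\,y_{f|_i}$. Then $Y_0=y\overline{\chi_f}$, and $Y_h$ is the constant $\hat y(f)$. Therefore

$$Z_f-\hat y(f)=\sum_{i<h}\mathcal A(I-\Pi_{i+1})Y_i.$$

Split each $Y_i$ by Lemma 4(a). The operator $I-\Pi_{i+1}$ has norm at most 1 on $L_2$ and at most 2 on $L_1$. By (4) and (5), the $i$th term has expected absolute value at most $2\eta\sqrt\lambda+8\lambda\eta$. Hence

$$\mathbb E|Z_f-\hat y(f)|\le10\lambda^2\eta=\frac{10}{\lambda\sqrt q}.$$

So the error exceeds $1/(2\sqrt q)$ with probability at most $20/\lambda$. The medians are therefore correct for all $f\in F$ whp. ∎

**Proposition 8.** With this estimator, Heavy is nonadaptive and runs in time $Pq\,2^{O(\sqrt{\log q\log\lambda})}\lambda^{O(1)}$.

*Proof.* We read the sumsets of all possible profiles, so no query location depends on an answer.

Fix a profile and put $j_M=0$. We compute the $Z_f$ by summing out one list at a time. Start with

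$$T_M(\mathrm{root};w_0,\dots,w_{M-1})=y(w_0+\dots+w_{M-1}).$$

For $r=M-1,\dots,0$, and for each distinct node $c=f|_{j_r}$ with $f$ of this profile, compute the table

$$T_r(c;w_0,\dots,w_{r-1})=\frac1K\sum_{w_r\in W_r}\overline{\chi_c(w_r)}\;T_{r+1}(c|_{j_{r+1}};w_0,\dots,w_r).$$

Then $Z_f=T_0(f)$.

At stage $r\ge1$, each node is the root or a child of a node of $\mathcal L_r$. By (2), the stage costs

$$(1+P|\mathcal L_r|)K^{r+1}\lambda^{O(1)}\le PKq\lambda^{O(1)},$$

where we used $K^M\le K\lambda^6q$. Stage 0 costs $K|F|\lambda^{O(1)}$. There are at most $\lambda^M$ profiles, and each needs $K^M$ values of $y$ per repetition.

Now let $q$ be the precision of the initial call, and put $R=1+\log q/\log K$. The recursion depth and every value of $M$ are $O(R)$. Define the *weight* of a call as its precision times the number of queries to the original signal needed for one value of its input.

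A subcall has at most $\lambda^7$ times the weight of its caller, and each call makes $\lambda^{O(1)}$ subcalls. So there are $\lambda^{O(R)}$ calls. Each has weight at most $q\lambda^{O(R)}$ and candidate lists of size at most $Pq\lambda^{O(R)}$. The total time is $PKq\lambda^{O(R)}$. Choose $K=\lceil\lambda^{28}2^{\sqrt{\log q\log\lambda}}\rceil$. ∎

## 5. Arbitrary groups, by implicit checksums

We now remove the dependence on the prime factors. We hash the part of the group with large primes into a 2-group, and read a key from each heavy bucket. Hashing with the Dirichlet kernel and reading keys from phases are standard tools [GMS, HIKP].

**Proposition 9.** On every finite abelian group, Heavy can be implemented nonadaptively in either of two ways.

1. It runs in the time stated in Theorem 2.
2. It runs in time $\Gamma q^\gamma$, and its queries lie on at most $\Gamma$ sumsets with sides of size at most $\Gamma\sqrt q$. Here $\Gamma=2^{O(\sqrt{\log q})}\lambda^{O(1)}$.

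*Proof.* Normalize $\|x\|_2=1$. Let $P=2^{\lceil\sqrt{\log q}\rceil+5}$. Let $t$ be the least positive integer with $(P/13)^t\ge\lambda^2q$, and put $\kappa=(2/\pi)^t$. Then $t=O(\sqrt{\log q}+\log\lambda)$.

By trial division and the Chinese remainder theorem, write $G=S\times R$, where the primes dividing $|S|$ are at most $P$ and those dividing $|R|$ exceed $P$. Write $R=\prod_i\mathbb Z_{r_i}$, with standard generators $\mathbf e_i$. Let

$$\Omega=\{0\}\cup\{2^j\mathbf e_i:0\le j\le\lceil\log r_i\rceil\},$$

so that $|\Omega|\le\lambda$.

*Hashing.* Draw $u,a_1,\dots,a_t\in R$ independently and uniformly. For each $w\in\Omega$, define a function on $H=S\times\mathbb Z_P^t$ by

$$y_w(s,v)=x\Big(s,\;u+w+\sum_lv_la_l\Big),\qquad 0\le v_l<P.$$

All prime factors of $|H|$ are at most $P$. Compute $z_w=\mathrm{Heavy}(y_w,\lambda^3q/\kappa^2)$.

For a frequency $g$ of $R$, write $\chi_g(a_l)=e(\theta_l(g))$. Let $b_l(g)$ be the integer nearest to $P\theta_l(g)$, taken modulo $P$. The *bucket* of $f=(f_S,f_R)$ is the frequency $\beta(f)=(f_S,b(f_R))$ of $H$. With $\Delta(\theta)=\frac1P\sum_{v=0}^{P-1}e(v\theta)$, we have

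$$\hat y_w(\beta(f))=\sum_g\hat x(f_S,g)\,\chi_g(u+w)\prod_l\Delta\big(\theta_l(g)-b_l(f_R)/P\big).$$

Let $\rho(f)$ be the product for $g=f_R$. Since $|\Delta(\theta)|\ge2/\pi$ for $|\theta|\le1/(2P)$, we have $|\rho(f)|\ge\kappa$.

Now let $g\ne f_R$. The differences $\psi_l=\theta_l(g)-\theta_l(f_R)$ are independent and uniform on $\frac1o\mathbb Z/\mathbb Z$, where $o>P$ is the order of $g-f_R$. Write $\|\theta\|$ for the distance to the nearest integer. From $|\Delta(\theta)|\le\min\{1,1/(2P\|\theta\|)\}$, the $l$th factor has squared magnitude at most $\min\{1,(P\|\psi_l\|)^{-2}\}$. The mean of this bound is at most $1/o+4/P\le5/P$.

Averaging over $u$ removes cross terms. So the total contribution of all $g\ne f_R$ has second moment at most

$$(5/P)^t\le\kappa^2/(\lambda^2q).$$

By Markov's inequality, it exceeds $\kappa/(40\sqrt q)$ with probability $O(\lambda^{-2})$.

Also $\mathbb E\|y_w\|_2^2=1$, so $\|y_w\|_2\le\lambda$ except with probability $\lambda^{-2}$. In that case Heavy whp has error at most $\kappa/\sqrt{\lambda q}\le\kappa/(40\sqrt q)$. Thus, for each fixed $f$, with probability at least $0.9$,

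$$\big|z_w(\beta(f))-\rho(f)\hat x(f)\chi_{f_R}(u+w)\big|\le\frac{\kappa}{20\sqrt q}\qquad\text{for all }w\in\Omega.\tag{6}$$

*Reading a key.* For each bucket $\beta=(f_S,b)$ in the support of $z_0$, treat $z_w(\beta)/z_0(\beta)$ as an estimate of $\chi_g(w)$ for an unknown $g$. Round its argument to a multiple of $1/16$ of a turn.

Suppose $\beta=\beta(f)$, inequality (6) holds, and $|\hat x(f)|\ge1/(2\sqrt q)$. Then numerator and denominator have relative error at most $1/10$. With $g=f_R$, we therefore know each $2^jg_i/r_i$ modulo 1 to within $1/8$.

Process $j$ in decreasing order. Halving the current estimate for $j+1$ gives two candidates at distance $1/2$. The measurement for $j$ selects the right one, and the error halves. The final error is at most $1/(8r_i)$, so rounding recovers $g_i$. In other buckets the same procedure may return an arbitrary key.

*The implicit checksum.* Accept the key $f=(f_S,g)$ read from $\beta$ only if $\beta(f)=\beta$. In that case give it the value

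$$z_0(\beta)\big/\big(\rho(f)\chi_g(u)\big).$$

All other frequencies get the value zero.

Fix any frequency $f$, heavy or not, for which (6) holds. It can receive a value only from its own bucket, and that value is within $1/(20\sqrt q)$ of $\hat x(f)$. If it receives no value, then $|\hat x(f)|<1/(2\sqrt q)$. So even a false key that passes the test gets an accurate value.

Coordinatewise medians of $\lambda$ repetitions thus have error at most $1/\sqrt q$ everywhere, whp. To get a $4q$-sparse output, run this with $16q$ in place of $q$ and apply the selection rule.

*Cost.* Both $P$ and $\kappa^{-2}$ are at most $2^{O(\sqrt{\log q})}\lambda^{O(1)}$. Using Proposition 8 on $H$ gives the first implementation.

For the second, use Proposition 6. The map $(s,v)\mapsto(s,\sum_lv_la_l)$ is additive up to a carry term $P\sum_{l\in I}a_l$, for some $I\subseteq[t]$. Hence the image of a sumset in $H$ is covered by $2^t$ sumsets in $G$ of the same dimensions. ∎

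This proves Theorem 2.

## 6. Self-correcting peeling

The following thresholding bound is standard; see [PW].

**Lemma 10.** If $\|\hat x-z'\|_\infty\le\alpha$ and $z$ keeps the $2k$ largest entries of $z'$, then $\|\hat x-z\|_2^2\le\sigma_k^2+10k\alpha^2$.

*Proof.* Let $S$ be the $2k$ retained positions and $S^*$ the $k$ largest positions of $\hat x$. Put $a=|S^*\setminus S|\le k$, so that $|S\setminus S^*|=a+k$. Let $\mu$ be the minimum of $|\hat x|$ on $S\setminus S^*$. Then $|\hat x|\le\mu+2\alpha$ on $S^*\setminus S$. Therefore

$$\begin{aligned}\|\hat x-z\|_2^2-\sigma_k^2&\le2k\alpha^2+a(\mu+2\alpha)^2-(a+k)\mu^2\\&\le6k\alpha^2+k(4\mu\alpha-\mu^2)\le10k\alpha^2.\qquad∎\end{aligned}$$

**Proof of Theorem 1(a).** Let $q=20k/\varepsilon$. If $q>N$ or $\log(1/\delta)>N$, a full FFT meets the stated bounds. Otherwise start from $z_0=0$ and repeat, with fresh randomness,

$$z'_n=z_n+\mathrm{Heavy}(x-z_n^\vee,q),\qquad z_{n+1}=\text{the }2k\text{ largest entries of }z'_n.$$

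A wrong entry of $z_n$ simply becomes a coefficient of the next residual.

Put $E_n=\|\hat x-z_n\|_2^2$. Whp, $\|\hat x-z'_n\|_\infty^2\le E_n/q$ in every round. Lemma 10 gives $E_{n+1}\le\sigma_k^2+(\varepsilon/2)E_n$. Hence

$$E_n\le(1+\varepsilon)\sigma_k^2+2^{-n}E_0.\tag{7}$$

Return $z_n$ and $z'_n$ for $n=\lceil\log(1/\delta)\rceil$. Both guarantees follow.

Implement Heavy by Proposition 6 if the primes are bounded, and by Proposition 9(2) otherwise. In both cases the queries are nonadaptive and lie on a few sumsets. Lemma 3 evaluates $z_n^\vee$ on all of them in time $\Gamma^{O(1)}q^\gamma$. Running the argument with a slightly smaller admissible $\gamma$ absorbs the factor $2^{O(\sqrt{\log q})}$ in the time. The query bounds are the total sizes of the sumsets. ∎

## 7. Removing the dependence on dynamic range

Now let $P$ be a constant. By (7), it suffices to start from a very crude approximation, one with $E_0\le2^{\mathrm{polylog}\,N}\sigma_k^2$.

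**Proposition 11.** There is a random list of $\tilde O(k^{1+\zeta})$ points and a deterministic decoder with running time $\tilde O(k^\gamma)$ such that, whp, the following holds for all $y$ with $k$-sparse spectrum and all $\nu\ge0$. Given the values of $y$ on the list, each with error at most $\nu$, the decoder returns an $O(k)$-sparse $z$ with

$$\|\hat y-z\|_1\le2^{\mathrm{polylog}\,N}\,\nu.$$

The decoder is not given $\nu$.

In particular, a single sample set allows exact recovery of all $k$-sparse signals in subquadratic time.

### 7.1 The samples

Fix a large constant $M$. Let $K=\max\{2,\lceil k^{1/M}\rceil\}$ and $J=2PK$. Then $k\le K^M=O(k)$.

We use the restricted isometry theorem for Fourier matrices ([RV]; in this form, [FR, Theorem 12.31]). Take $C'J\ln^4N$ or more independent uniform points in an abelian group of order $N$, where $C'$ is an absolute constant. With probability at least $1-N^{-\ln^3N}$, the empirical mean of $|a^\vee|^2$ is at least $\|a\|_2^2/2$ for every $J$-sparse $a$.

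Apply this to $G_i\times\mathbb Z_{N/|G_i|}$ and project to $G_i$. Whp we obtain lists $W_i$ in $G_i$, of size $\tilde O(K)$, such that

$$\|a\|_2^2\le2\,\mathbb E_{w\in W_i}\Big|\sum_ca_c\chi_c(w)\Big|^2$$

for all $J$-sparse vectors $a$ on the nodes of depth $i$. Since $y(u+w)=\sum_c\chi_c(w)y_c(u)$ for $w\in G_i$, we get the following property.

**Separation.** Suppose the spectrum of $y$ lies below a known set of at most $J$ nodes of depth $i$. From the values of $y$ on $u+W_i$, each with error at most $\nu$, least squares recovers every $y_c(u)$ with error at most $2\nu$. In particular, if $|y|\le\nu$ on $u+W_i$, then $|y_c(u)|\le2\nu$.

Let $W$ consist of all the $W_i$, the element $0$, and one element $g_i\in G_i\setminus G_{i-1}$ for each $i$. Write $rW$ for the $r$-fold sumset, indexed by $W^r$, with $0W=\{0\}$. The sample list is $(M+1)W$.

**Lemma 12.** Put $B_0=1$ and $B_r=(1+2JB_{r-1})^\ell$. If $\hat y$ is $(2K)^r$-sparse and $|y|\le\nu$ on $rW$, then $\|\hat y\|_1\le B_r\nu$.

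*Proof.* The case $r=0$ is clear. For $r\ge1$, call a node *crowded* if more than $(2K)^{r-1}$ support points lie below it. Each depth has fewer than $2K$ crowded nodes, and no leaf is crowded.

Let $y^{[0]}=y$. For $i\ge1$, let $y^{[i]}$ be the part of $y$ below the crowded nodes of depth $i$. Let $\nu_i$ be the maximum of $|y^{[i]}|$ on $rW$.

The function $y^{[i-1]}$ occupies at most $J$ nodes of depth $i$. By separation, each component is at most $2\nu_{i-1}$ on $(r-1)W$. Apply the induction hypothesis to the components that are not crowded. It shows that the spectrum of $y^{[i-1]}-y^{[i]}$ has $\ell_1$ norm at most $2JB_{r-1}\nu_{i-1}$. In particular, $\nu_i\le(1+2JB_{r-1})\nu_{i-1}$.

Since $y^{[\ell]}=0$, summing the resulting geometric series over $i$ proves the claim. ∎

### 7.2 The decoder

The procedure $\mathrm{Decode}_r$ takes an array $Y$ on $(r+1)W$ and always returns a $K^r$-sparse vector.

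For $r=0$, descend from the root. At depth $i$, choose the child $c$ that minimizes $|Y(g_i)-\chi_c(g_i)Y(0)|$. Return the leaf reached, with value $Y(0)$.

For $r\ge1$, start with $z=0$ and with the root as the only *live* node. For $i=1,\dots,\ell$:

1. Evaluate $Y-z^\vee$ on $(r+1)W$.
2. For each $u\in rW$, apply least squares on $u+W_i$, using the at most $PK$ children of the live nodes. This gives an array $Y_c$ on $rW$ for each such child $c$.
3. Compute $z_c=\mathrm{Decode}_{r-1}(Y_c)$ and its *misfit*, the maximum of $|Y_c-z_c^\vee|$ on $rW$.
4. If $i<\ell$, the $K$ children of largest misfit become the live nodes (all children, if there are fewer than $K$). If $i=\ell$, no node stays live. *Retire* every other child $c$ by adding $z_c$ to $z$.

Finally, return the $K^r$ largest entries of $z$.

**Lemma 13.** Put $A_0=2P+1$ and $A_r=2(1+6JA_{r-1}B_r)^\ell$. If $\hat y$ is $K^r$-sparse and $|Y-y|\le\nu$ on $(r+1)W$, then $\|\hat y-\mathrm{Decode}_r(Y)\|_1\le A_r\nu$.

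*Proof.* Let $r=0$ and $y=a\chi_f$. The correct child has score at most $2\nu$. The values of two siblings at $g_i$ differ by a factor that is a nontrivial root of unity of order at most $P$. So a wrong child has score at least $4|a|/P-2\nu$. If $|a|>P\nu$, we find $f$ and the error is at most $\nu$. Otherwise the error is at most $2|a|+\nu\le A_0\nu$.

Now let $r\ge1$ and write $A=A_{r-1}$. After iteration $i$, let $y^{[i]}$ be the part of $y$ below the live nodes, and put

$$\epsilon_i=\nu+\|\hat y-\hat y^{[i]}-z\|_1.$$

Thus $\epsilon_0=\nu$. The array computed in step 1 of iteration $i$ differs from $y^{[i-1]}$ by at most $\epsilon_{i-1}$. By separation, $|Y_c-y_c|\le2\epsilon_{i-1}$ on $rW$.

If $\hat y_c$ is $K^{r-1}$-sparse, induction gives $\|\hat y_c-z_c\|_1\le2A\epsilon_{i-1}$. The misfit of $c$ is then at most $4A\epsilon_{i-1}$. Fewer than $K$ children fail this sparsity condition, and none do when $i=\ell$. Hence every retired child has misfit at most $4A\epsilon_{i-1}$, whatever its sparsity.

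For a retired child, therefore, $|y_c-z_c^\vee|\le6A\epsilon_{i-1}$ on $rW$. This difference has at most $2K^r\le(2K)^r$ frequencies. Lemma 12 gives

$$\|\hat y_c-z_c\|_1\le6AB_r\epsilon_{i-1}.$$

Summing over the retired children, $\epsilon_i\le(1+6JAB_r)\epsilon_{i-1}$. At the end $y^{[\ell]}=0$. Since $\hat y$ is $K^r$-sparse, the final truncation at most doubles the error. ∎

**Proof of Proposition 11.** Run $\mathrm{Decode}_M$. Since $M$ is constant, the recurrences give $\log A_M=\mathrm{polylog}\,N$.

Let $n=\tilde O(K)$ be an upper bound on both $|W|$ and $PK\ell$. There are at most $n^{M-r}$ calls to $\mathrm{Decode}_r$. In one call, least squares costs $\tilde O(n^{r+3})$. The call also makes $O(n)$ evaluations of vectors with at most $n^r$ entries on $rW$ or $(r+1)W$. Both are sumsets with two sides of size at most $n^{(r+2)/2}$. By Lemma 3, the call costs $\tilde O(n^{\gamma(r+3)})$, excluding its subcalls.

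The total time is $\tilde O(n^{\gamma(M+3)})=\tilde O(k^{\gamma(1+3/M)})$. The number of samples is at most $n^{M+1}=\tilde O(k^{1+1/M})$. Start from a slightly smaller admissible $\gamma$ and take $M$ large enough. ∎

**Proof of Theorem 1(b).** Let $\hat y$ be the best $k$-sparse approximation of $\hat x$. Then $|x-y|\le\sqrt N\sigma_k$ everywhere. Proposition 11 gives an $O(k)$-sparse $z_0$ with $E_0\le2^{\mathrm{polylog}\,N}\sigma_k^2$.

Run the iteration of Section 6 from this $z_0$, with $\varepsilon/2$ in place of $\varepsilon$. As there, we may assume $k/\varepsilon\le N$. By (7), after $\mathrm{polylog}\,N$ rounds we have $E_n\le(1+\varepsilon)\sigma_k^2$. Both guarantees follow with $\delta=0$. Each round takes time $\tilde O((k/\varepsilon)^\gamma)$ and makes $\tilde O(k/\varepsilon)$ nonadaptive queries. ∎
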